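# Smooth free boundaries, uniqueness and sharp asymptotics for the porous medium equation with fractional pressure

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Caffarelli–Vázquez equation $u_t=\operatorname{div}(u\nabla(-\Delta)^{-s}u)$ for $N\ge2$ and $0<s<1$. The initial datum is a droplet of finite smoothness and arbitrary size that vanishes like $\operatorname{dist}^{1-s}$ at its edge. We prove that, on some time interval, the weak solution is unique and its free boundary becomes $C^\infty$ instantly. Near the Barenblatt profile this holds for all time, and we obtain the sharp convergence rates in every $C^j$ norm, up to the free boundary.

## 1. Introduction

Let $N\ge2$, $0<s<1$, $a=1-s$ and $\sigma\in\{0,1\}$. Consider

$$\partial_tu=\operatorname{div}(u\nabla p),\qquad p=\Gamma*u+\tfrac\sigma2|x|^2,\qquad \Gamma(x)=c_*|x|^{2s-N}.\tag{1}$$

For $\sigma=0$ this is the equation of Caffarelli and Vázquez [3], up to the unit of time. The case $\sigma=1$ is the same equation in self-similar variables. Indeed, $u$ solves it exactly when $\Lambda^{-N}u(\log\Lambda,x/\Lambda)$ solves the case $\sigma=0$, where $\Lambda=(1+(N+2a)t)^{1/(N+2a)}$.

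Let $B$ be the unit ball and $\rho(z)=\frac12(1-|z|^2)$. We choose $c_*>0$ so that the Barenblatt profile $U=\rho_+^a$ of [1, 4] is stationary for $\sigma=1$.

### Previously known results

**Regularity.** Weak solutions exist [3, 15] and propagate with finite speed [3], so they have a free boundary. They are Hölder continuous [5]. For the local equation ($s=0$), smoothness of nondegenerate free boundaries is due to Daskalopoulos–Hamilton [9] and Koch [14]. I know of no counterpart for (1) with $N\ge2$, even for short times or near $U$.

**Uniqueness.** It is known for $N=1$ [2] and is a standing problem in higher dimensions [19]. Smooth densities give unique local solutions [8]. The modulated energy method [10] gives weak–strong uniqueness when the velocity is Lipschitz. Jiang, Qiao, Wu and Zhang [13] extend this to densities in $B^{2-2s}_{\infty,\infty}$. A front of Barenblatt type is only $C^{1-s}$, so none of these results applies to it.

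**Large times.** Caffarelli and Vázquez proved convergence to $U$ and raised the question of a spectral gap [4, §8]. Carrillo, Huang, Santos and Vázquez obtained an exponential rate for $N=1$ [6]. For $N\ge2$, Carrillo, Guimarães, Padilla-Garza and Shu [7] recently proved convergence in Hölder norms, without a rate.

### New results

A **$C^M$ droplet** is a function equal to $v^{a}$ on a domain $\Omega$ and to $0$ elsewhere, where:

- $\bar\Omega$ is the image of $\bar B$ under a $C^M$ embedding;
- $v\in C^M(\bar\Omega)$ is positive in $\Omega$;
- $v=0$ and $\nabla v\ne0$ on $\partial\Omega$.

A **weak solution** of (1) with $\sigma=0$ is a distributional solution of the initial value problem with

$$0\le u\in L^\infty(0,T;L^1\cap L^\infty),\qquad \nabla p\in L^2((0,T)\times\mathbb R^N).$$

For droplet data, the solutions constructed in [3, 15] belong to this class, since they are bounded and lie in $L^2_tH^{1-s}_x$.

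**Theorem 1.** *There is $M=M(N)$ with the following property. For every $C^M$ droplet $u_0$ there is $T>0$ such that (1) with $\sigma=0$ has exactly one weak solution on $[0,T]$. For $0<t\le T$, $u(t)$ is a $C^\infty$ droplet and the free boundary is a $C^\infty$ hypersurface in space-time. On the positivity set, $u^{1/(1-s)}$ and $p$ are $C^\infty$ in $(t,x)$ up to the free boundary for these times.*

**Theorem 2.** *There is $\varepsilon_*=\varepsilon_*(N,s)>0$ with the following property. Suppose that*

$$u_0=(v_0)_+^a\mathbf 1_{B_2},\qquad \|v_0-\rho\|_{C^M(\bar B_2)}\le\varepsilon\le\varepsilon_*,\qquad \int u_0=\int U .$$

*Then Theorem 1 holds for every $T$. In self-similar variables the support is $\{R(t,z)z:z\in\bar B\}$, where $u(t,Rz)=(\rho(z)R^2)^a$ and*

$$\|R(t)-1\|_{C^j(\bar B)}\le C_j\,\varepsilon\, e^{-t}\qquad(t\ge1,\ j\ge0).$$

*If $\int xu_0=0$, then $e^{-t}$ can be replaced by $e^{-\lambda_*t}$, where*

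$$\lambda_*=2-\frac{4s}{N+2}.$$

*Both rates are sharp.*

The mass condition is only a normalization. We do not treat rough data or supports of other topology, and uniqueness for general data remains open.

### Method

The starting point is the key idea of Seis's work on the thin film equation [18]. A von Mises transformation freezes the free boundary on the unit ball, and the linearization is then analysed through a porous medium operator $L$. In [18] the linearization is $L^2+NL$. Here it commutes with $L$ and is comparable to $L^{1-s}$.

The fixed point argument of [18] does not carry over, because transport along the free boundary has higher order than the dissipation. We use instead that Riesz potentials on the ball respect polynomial degree. This gives an energy estimate without loss of derivatives. For uniqueness we add to the modulated energy a term that penalizes mass outside the droplet.

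## 2. Calculus on the ball

Let $d\mu=\rho^{-s}dz$ on $B$, with inner product $\langle\cdot,\cdot\rangle$ and norm $\|\cdot\|$. Let $\mathcal P_d$ be the polynomials of degree at most $d$. Let $\Pi_d$ be the orthogonal projection onto $\mathcal V_d=\mathcal P_d\ominus\mathcal P_{d-1}$, and put

$$\mathcal N=\sum_{d\ge0}(1+d)\Pi_d .$$

An operator $W$ has *bandwidth* $e$ if $\Pi_{d'}W\Pi_d=0$ for $|d-d'|>e$. This holds when $W$ and its adjoint both raise degrees by at most $e$.

We use two classical facts.

* **Jackson.** A $C^m$ function on $\bar B$ or $\bar B\times\bar B$ is uniformly within $Cd^{-m}\|f\|_{C^m}$ of a polynomial of degree at most $d$, which depends linearly on $f$. A smooth function on a cube has approximants of degree $d$ converging faster than any power of $d$ in every $C^m$.
* **Markov.** For $f\in\mathcal P_d$, $\|\nabla f\|_{L^\infty(B)}\le d^2\|f\|_{L^\infty(B)}$.

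For $g(z,z',\omega)$ on $\bar B\times\bar B\times S^{N-1}$, always assumed continuous and **even in $\omega$**, define

$$K[g]f(z)=\int_Bg\Big(z,z',\frac{z'-z}{|z'-z|}\Big)\Gamma(z-z')f(z')\,d\mu(z'),\qquad K=K[1].$$

For a symmetric matrix field $A$ define

$$L_Af=-\rho^s\operatorname{div}(\rho^aA\nabla f),\qquad L=L_I=-\rho\Delta+a\,z\cdot\nabla .$$

The next two lemmas are related to the transmission property [12] and to the Jacobi polynomial formulas of [11]. We give direct proofs.

**Lemma 1.**

1. *If $g$ is a polynomial of degree at most $e$ in $(z,z')$, then $K[g]\mathcal P_d\subset\mathcal P_{d+e}$ and $K[g]$ has bandwidth $e$.*
2. *For every $m\geq0$, $\|K[g]f\|_{C^m}\le C_m\|g\|_{C^{2m+1}}\|f\|_{C^{2m+1}}$.*

*Proof.* Fix $z\in B$ and $\omega$. Write $2\rho(z+t\omega)=(t_+-t)(t-t_-)$ with $t_-<0<t_+$, and set

$$I_j(z,\omega)=\int_{t_-}^{t_+}t^j|t|^{2s-1}(2\rho(z+t\omega))^{-s}\,dt .$$

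The function $\zeta^{-1}(1-t_+/\zeta)^{-s}(1-t_-/\zeta)^{-s}$ is holomorphic off $[t_-,t_+]$ and has integrable singularities. On both $(t_-,0)$ and $(0,t_+)$, its boundary value from above has imaginary part $-\sin(\pi s)|t|^{2s-1}(2\rho(z+t\omega))^{-s}$. Computing its Laurent coefficients at infinity by Cauchy's theorem gives

$$\sum_{j\ge0}I_jx^j=\frac{\pi}{\sin\pi s}\big(1+2(z\cdot\omega)x-2\rho(z)x^2\big)^{-s}.$$

Thus $I_j$ is a polynomial of degree at most $j$ in $z$.

Since $g$ is even in $\omega$, polar coordinates give

$$K[g]f(z)=\frac{c_*}2\int_{S^{N-1}}\int_{t_-}^{t_+}g(z,z+t\omega,\omega)f(z+t\omega)\,|t|^{2s-1}\rho(z+t\omega)^{-s}\,dt\,d\omega .$$

In part 1, the factor $gf$ has degree at most $d+e$ in $(z,t)$, so $K[g]f\in\mathcal P_{d+e}$. The adjoint has the same form. This proves part 1.

For part 2, use Jackson to write $g\,f(z')=\sum_jh_j$, where $h_j$ is even in $\omega$, has degree at most $2^j$, and satisfies

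$$\|h_j\|_\infty\le C2^{-j(2m+1)}\|g\|_{C^{2m+1}}\|f\|_{C^{2m+1}}.$$

Since $I_0$ is constant, $\|K[h_j]1\|_\infty\le C\|h_j\|_\infty$. Part 1 and Markov give $\|K[h_j]1\|_{C^m}\le C2^{2jm}\|h_j\|_\infty$. Sum over $j$. ∎

For $d=2n+l$, let $\mathcal V_{n,l}\subset\mathcal V_d$ consist of the elements with leading part $|z|^{2n}Y$, where $Y$ is harmonic and homogeneous of degree $l$. For fixed $d$ these spaces are inequivalent irreducible $O(N)$-modules with sum $\mathcal V_d$.

Both $L$ and $K$ are symmetric, preserve each $\mathcal P_d$, and commute with $O(N)$. They therefore act on $\mathcal V_{n,l}$ as scalars $\ell_{n,l}$ and $\kappa_{n,l}$, which can be read off from leading parts. Since $\hat\Gamma>0$, we have $\kappa_{n,l}>0$.

**Lemma 2.** *We have $\ell_{n,l}=n(2n+2l+N-2)+a(2n+l)$. For $n+l\ge1$,*

$$\kappa_{n,l}=\kappa_{0,1}\frac{(a)_n}{n!}\,\vartheta_{n+l},\qquad \vartheta_j=\prod_{i=1}^{j-1}\frac{N+2i-2s}{N+2i},$$

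*where $(a)_n=a(a+1)\cdots(a+n-1)$.*

*Proof.* The first formula follows from $\Delta(|z|^{2n}Y)=2n(2n+2l+N-2)|z|^{2n-2}Y$.

Differentiation commutes with convolution, so

$$\partial_iK(\rho f)=K(\rho\,\partial_if-az_if).\tag{2}$$

Take $f=|z|^{2n}Y$. Write $z_iY=Y_i^++|z|^2\partial_iY/(N+2l-2)$ with $Y_i^+$ harmonic; the last term is absent if $l=0$. Comparing the coefficients of $|z|^{2n}Y_i^+$ in (2) gives

$$(n+1)\kappa_{n+1,l}=(n+a)\kappa_{n,l+1}.$$

For $n=0$ and $l\ge1$, the coefficients of $|z|^2\partial_iY$ give

$$(N+2l)\kappa_{1,l}=(N+2l-2s)\kappa_{1,l-1}.$$

These recurrences imply the formula. ∎

By (2), $\nabla K\rho=-a\kappa_{0,1}z$. Our choice of $c_*$ therefore means $a\kappa_{0,1}=1$.

The eigenvalue of $LK$ on $\mathcal V_{0,l}$ is then $l\vartheta_l$ for $l\ge1$. It increases strictly with $l$, because $N+2l>2s(l+1)$. For $n\ge1$ we have $(a)_n/(a\,n!)\ge1/n$ and $\ell_{n,l}\ge2n(n+l)$, so the eigenvalue on $\mathcal V_{n,l}$ is at least $2$. Hence

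$$LK=1\ \text{ on }\mathcal V_1,\qquad LK=\lambda_*\ \text{ on }\mathcal V_{0,2},\qquad LK\ge\lambda_*\ \text{ on }\mathcal P_1^\perp .\tag{3}$$

### Function spaces

Set

$$|f|_\theta=\|(1+L)^{\theta/2}f\|,\qquad \|f\|_{k,\theta}=|\mathcal N^kf|_\theta .$$

Let $\mathcal H^\theta$ be the completion of the polynomials under $|\cdot|_\theta$. Since $1+\ell_{n,l}\asymp(n+1)(n+l+1)$,

$$\mathcal N\lesssim1+L\lesssim\mathcal N^2.\tag{4}$$

By Markov, $f\in\mathcal P_d$ satisfies $|f|\ge\frac12\|f\|_\infty$ on a set of measure at least $c(1+d)^{-2N}$. Thus $\|f\|_\infty\lesssim(1+d)^N\|f\|$. Markov and Jackson now give, for general $f$,

$$\|f\|_{C^m}\lesssim\|f\|_{2m+N+1,0},\qquad \|f\|_{m,0}\lesssim\|f\|_{C^{m+1}}.\tag{5}$$

Lemma 2 gives $\kappa_{n,l}\asymp(1+\ell_{n,l})^{-s}$. Since $2s<N$, the $\dot H^{-s}$ and $H^{-s}$ norms are equivalent for distributions supported in a fixed ball. Therefore

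$$|f|_{-s}^2\asymp\langle Kf,f\rangle\asymp\|f\mu\|_{H^{-s}(\mathbb R^N)}^2.\tag{6}$$

The vector fields $Z_i=\partial_i-z_i\,z\cdot\nabla$ are tangent to $\partial B$. Their adjoints are $Z_i^*=-Z_i+(N+1-2s)z_i$. For a vector field $\beta$, put

$$T_\beta f=\sum_iZ_i^*(\beta_if).$$

Fix $m_0=2N+11$.

**Lemma 3.**

1. $|K[g]f|_s\lesssim\|g\|_{C^{m_0}}|f|_{-s}$.
2. *For $0\le\theta\le2$, $|L_Af|_{\theta-2}\lesssim\|A\|_{C^1}|f|_\theta$. If $A$ is uniformly positive definite, then $1+L_A:\mathcal H^\theta\to\mathcal H^{\theta-2}$ is an isomorphism. Its bounds depend only on $\|A\|_{C^1}$ and the ellipticity constant.*
3. $|T_\beta f|_{s-2}\lesssim\|\beta\|_{C^3}\|f\|_{s,-s}$.

*Proof.* **1.** Extend $g$ periodically in $(z,z')$ and expand it as $\sum e^{i\nu\cdot z+i\nu'\cdot z'}g_{\nu\nu'}(\omega)$. Then

$$\sum(1+|\nu|)(1+|\nu'|)\|g_{\nu\nu'}\|_{C^2}\lesssim\|g\|_{C^{m_0}}.$$

A smooth dyadic piece of $g_{\nu\nu'}(x/|x|)\Gamma(x)$ at scale $r$ has Fourier transform bounded by $C\|g_{\nu\nu'}\|_{C^2}r^{2s}(1+r|\xi|)^{-2}$. The sum over scales is at most $C\|g_{\nu\nu'}\|_{C^2}|\xi|^{-2s}$. Multiplication by $e^{i\nu\cdot z}$ has norm $O(1+|\nu|)$ on $H^{-s}$. So (6) gives

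$$|\langle K[g]f,h\rangle|\lesssim\|g\|_{C^{m_0}}|f|_{-s}|h|_{-s}.$$

**2.** For smooth $f$ and a $C^1$ vector field $b$, integration by parts gives

$$\langle L_Af,b\cdot\nabla f\rangle=\frac a2\int(b\cdot z)\,A\nabla f\cdot\nabla f\,d\mu+O\Big(\int\rho^a|\nabla f|^2dz\Big).\tag{7}$$

Let $A$ be positive definite and take $b=z$. Since $\int\rho^a|\nabla f|^2\lesssim\langle L_Af,f\rangle$ and $|z|^2+2\rho=1$, we obtain $\|\nabla f\|\lesssim\|L_Af\|+\|f\|$.

Next, $\rho A:\nabla^2f=-L_Af+O(|\nabla f|)$. On a Whitney ball of radius $r\asymp\rho$ use the interior estimate

$$\int_{B_r}|\nabla^2f|^2\lesssim\int_{B_{2r}}\big(|A:\nabla^2f|^2+r^{-2}|\nabla f|^2\big).$$

Multiplying by $r^{2-s}$ and summing yields

$$\|f\|+\|\nabla f\|+\|\rho\nabla^2f\|\asymp\|(1+L_A)f\| .$$

The case $A=I$ identifies the left side with $|f|_2$, up to constants. This gives the case $\theta=2$, with surjectivity from the method of continuity. Duality gives $\theta=0$, and interpolation gives the rest. The same argument shows that $C^2$ functions are multipliers of $\mathcal H^\theta$ for $|\theta|\le2$.

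**3.** The operator $\sum_i Z_i^*\partial_i$ is symmetric and preserves each $\mathcal P_d$. It equals $d(d+N-2s)$ on $\mathcal V_d$. Since $\sum|Z_if|^2\le\sum\partial_if\,Z_if$, we get $\|Z_i^*f\|\lesssim\|\mathcal Nf\|$.

Moreover $Z_i^*$ has bandwidth $1$ and changes the spherical harmonic degree by $\pm1$. It therefore connects $\mathcal V_{n,l}$ only to spaces $\mathcal V_{n',l'}$ with $|n-n'|,|l-l'|\le1$. On these, the eigenvalues of $1+L$ are comparable. Hence $|Z_i^*f|_\theta\lesssim\|f\|_{1,\theta}$ for every $\theta$.

Write $T_\beta f=\sum_i(\beta_iZ_i^*f-(Z_i\beta_i)f)$. The multiplier property and (4) give

$$|T_\beta f|_{s-2}\lesssim\|\beta\|_{C^3}\|f\|_{1,s-2}\lesssim\|\beta\|_{C^3}\|f\|_{s,-s}.\qquad∎$$

## 3. The von Mises transformation

A *reference* consists of a smooth embedding $\Psi$ of a ball $\bar B_{1+\delta}$ and a smooth function $\gamma>0$ on that ball. For $z\in\bar B$ and small $\tau$, define $\mathsf R(z,\tau)$ and $X(z,\tau)$ by

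$$\tau=a\int_1^{\mathsf R}\gamma(rz)\,r^{N+2a-1}dr,\qquad X=\Psi(\mathsf Rz).$$

For $w$ small in $C^1(\bar B)$, put $R(z)=\mathsf R(z,w(z))$ and $\Phi(z)=X(z,w(z))$. Then $\Phi$ is an embedding. Define $u[w]$ to be zero outside $\Phi(B)$ and

$$u[w](\Phi(z))=\frac{\gamma(Rz)}{|\det D\Psi(Rz)|}\,(\rho(z)R^2)^a .$$

For $\Psi=\mathrm{id}$ and $\gamma=1$ this is the transformation of [18], with a reparametrized unknown. In terms of measures,

$$u[w]\,dx=\Phi_\#(\eta\rho^adz),\qquad \eta=\gamma(Rz)R^{N+2a-1}(R+z\cdot\nabla R).$$

For every smooth $\varphi$,

$$\int\varphi\,u[w]=\int\varphi\,u[0]+\int_B\int_0^{w(z)}\varphi(X(z,\tau))\,d\tau\,d\mu(z).\tag{8}$$

To see this, let $\Theta(z)=\int_0^{R(z)}(\gamma\,\varphi\circ\Psi)(rz)\,r^{N+2a-1}dr$. Then $(z\cdot\nabla+N+2a)\Theta=\eta\,\varphi\circ\Phi$. Integrate against $\rho^a$ and use $(N+2a)\rho^a-\operatorname{div}(\rho^az)=a\rho^{-s}$. This gives $\int\varphi\,u[w]=a\int\Theta\,d\mu$, which implies (8).

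Define

$$K_wf(z)=\int\Gamma(\Phi(z)-\Phi(z'))f(z')\,d\mu(z'),\qquad A=\eta\,D\Phi^{-1}D\Phi^{-T},$$

$$P=p\circ\Phi=K_w(\rho\eta)+\tfrac\sigma2|\Phi|^2,\qquad F(w)=-L_AP .$$

The operator $K_w$ has the form $K[g]$. Indeed, put $h=z'-z$ and $\overline{\nabla w}=\int_0^1\nabla w(z+\theta h)\,d\theta$. Then $\Phi(z')-\Phi(z)=\mathsf Mh$, where $\mathsf M$ is the average of $X_z+X_\tau\otimes\overline{\nabla w}$ over the segment from $(z,w(z))$ to $(z',w(z'))$. We may take

$$g=\big(|\mathsf M\omega|^2+|h|^2-(h\cdot\omega)^2\big)^{s-N/2}.$$

The bracket is strictly positive on all of $\bar B\times\bar B\times S^{N-1}$ when $w=0$, because $\Psi$ is an embedding. It stays positive for small $w$. We record the resulting structure.

**(S)** *The coefficients $A,\eta,\eta^{-1},\Phi$ are fixed smooth functions of $(z,w,\nabla w)$. The kernel $g$ is a fixed smooth function of $(z,z',\omega,w(z),w(z'),\overline{\nabla w})$, even in $\omega$.*

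By Lemma 1, $F$ is continuous from $C^{2j+6}$ to $C^j$. It also maps smooth families of smooth functions to smooth families. Integration by parts gives

$$\langle F(w),\varphi\circ\Phi\rangle=-\int u[w]\,\nabla\varphi\cdot\nabla p .\tag{9}$$

By (8) and (9), $u[w(t)]$ solves (1) whenever

$$\partial_tw=F(w).\tag{10}$$

**Lemma 4.** *Let $V=A\nabla P$ and $\beta=\eta^{-1}\big(V+\frac1{2a}z\operatorname{div}V\big)$. For smooth $w$ and $f$,*

$$F'(w)f=-L_AK_wf-T_\beta f .$$

*Proof.* Replace $w$ by $w+\tau f$ in (9) and differentiate at $\tau=0$. The pressure is smooth in $(\tau,x)$ on the closed moving domain, so we may replace it by a smooth extension. By (8), $\partial_\tau u\,dx=\Phi_\#(f\mu)$. Hence $(\partial_\tau p)\circ\Phi=K_wf$ in $B$. With $\psi=\varphi\circ\Phi$ we find

$$\langle F'(w)f,\psi\rangle=-\langle f,b\cdot\nabla\psi\rangle-\langle L_AK_wf,\psi\rangle,\qquad b=D\Phi^{-1}\big(\nabla p\circ\Phi+F(w)X_\tau\big).$$

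We have $D\Phi^{-1}(\nabla p\circ\Phi)=V/\eta$. Also $D\Phi\,z=(R+z\cdot\nabla R)D\Psi(Rz)z$, which gives $D\Phi^{-1}X_\tau=z/(a\eta)$. Finally $F(w)=\rho\operatorname{div}V-a\,z\cdot V$. Combining these gives $b=(I-z\otimes z)\beta$, so $b\cdot\nabla=\sum\beta_iZ_i$. ∎

## 4. The energy inequality

Set $k_0=10m_0+N+5$ and $M=k_0+2$. By (4) and (5),

$$\|f\|_{C^{5m_0}}\lesssim\|f\|_{k_0-3,-1}.\tag{11}$$

Let $\mathcal U$ be the set of smooth $w$ with $\|w\|_{k_0,-1}<\varepsilon_0$. The small number $\varepsilon_0$ depends on the reference, but **not on the index $k$** used below.

Write $\|W\|_{\rm op}$ for the best constant in $|Wf|_{s-2}\le C\|f\|_{s,-s}$. By Lemmas 1, 3 and 4, $F'(w)$ is a finite sum of multilinear expressions in $(g,A,\eta,\eta^{-1},\Phi)$, each bounded from $C^{m_0}$ to this operator norm. In particular, on $\mathcal U$,

$$\|F'(w)\|_{\rm op}\le C,\qquad \|F'(w)-F'(\tilde w)\|_{\rm op}\le C\|w-\tilde w\|_{C^{m_0+1}}.\tag{12}$$

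The next proof uses Meyer's telescoping argument [16], with polynomial degree in place of frequency.

**Lemma 5.** *For $w\in\mathcal U$ and real $k\ge1$,*

$$\big|\mathcal N^k(F(w)-F(0))-F'(w)\mathcal N^kw\big|_{s-2}\le C_k\|w\|_{k-a/2,-s}.$$

*Proof.* Let $S_j$ be the spectral projection onto $\mathcal N\le2^j$, and let $S_{-1}=0$.

*Step 1: banded operators.* The $r$-th diagonal of an operator $W$ is $W_r=\sum_d\Pi_{d+r}W\Pi_d$. By orthogonality, $\|W_r\|_{\rm op}\le\|W\|_{\rm op}$. On $\mathcal V_d$, for $d+r\ge0$,

$$[\mathcal N^k,W_r]=\big((1+d+r)^k-(1+d)^k\big)W_r .$$

So if $W$ has bandwidth $e\ge1$ and $f=S_jf$, then

$$|[\mathcal N^k,W]f|_{s-2}\le C_k\,e^2(2^j+e)^{k-1}\|W\|_{\rm op}\|f\|_{s,-s}.\tag{13}$$

*Step 2: decomposition of $F'$.* Extend the fixed functions in (S) smoothly to cubes. Replace them by their Jackson approximants of degree $n$, keeping $A$ symmetric and $g$ even. Substitute these into the multilinear expression for $F'(w)$, and call the result $F'_n(w)$. Put $F'_0=0$ and $D_n=F_n'-F_{n-1}'$. Then $F'=\sum_{n\ge1}D_n$, and for every $m$,

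$$\|D_n(w)\|_{\rm op}\le C_mn^{-m},\qquad \|D_n(w)-D_n(\tilde w)\|_{\rm op}\le C_mn^{-m}\|w-\tilde w\|_{C^{m_0+1}}.$$

Suppose $w\in\mathcal P_d$ with $d\ge1$. The approximate coefficients are polynomials of degree at most $Cnd$. By Lemma 1, so are the resulting $P$ and $\beta$. Hence $D_n(w)$ has bandwidth $Cnd$.

For $v=S_jv\in\mathcal U$, write

$$F'(v)=\sum_nD_n(0)+\sum_{i=0}^j\sum_n\big(D_n(S_iv)-D_n(S_{i-1}v)\big).$$

The term with indices $(i,n)$ has bandwidth $Cn2^i$. By (11) its norm is at most $C_mn^{-m}2^{-3i}$. The terms $D_n(0)$ obey the same bounds with $i=0$. Summing (13) with $m>k+2$ gives

$$|[\mathcal N^k,F'(v)]f|_{s-2}\le C_k2^{j(k-1)}\|f\|_{s,-s}\qquad(f=S_jf).\tag{14}$$

*Step 3: telescoping.* Put $\delta_j=(S_j-S_{j-1})w$ and $w_{j,\tau}=S_{j-1}w+\tau\delta_j\in\mathcal U$. Then

$$F(w)-F(0)=\sum_j\int_0^1F'(w_{j,\tau})\delta_j\,d\tau .$$

The quantity to be estimated is therefore

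$$\sum_j\int_0^1\Big([\mathcal N^k,F'(w_{j,\tau})]\delta_j+\big(F'(w_{j,\tau})-F'(w)\big)\mathcal N^k\delta_j\Big)d\tau .$$

By (11) and (12), $\|F'(w_{j,\tau})-F'(w)\|_{\rm op}\le C2^{-3j}$. Together with (14), this bounds the sum by

$$C_k\sum_j2^{j(k-a)}|\delta_j|_{-s}\le C_k\|w\|_{k-a/2,-s}.\qquad∎$$

Let $A_0$ be the value of $A$ at $w=0$. Define

$$G=(1+L_{A_0})^{-1},\qquad (f,h)_k=\langle\mathcal N^kf,G\mathcal N^kh\rangle,\qquad E_k(w)=(w,w)_k\asymp\|w\|_{k,-1}^2 .$$

For $k=0$ this is an inhomogeneous version of Otto's Wasserstein metric tensor [17].

**Proposition 6.** *If $\varepsilon_0$ is small enough, there is $c>0$ such that for all $w\in\mathcal U$ and $k\ge1$,*

$$(F(w),w)_k\le-c\|w\|_{k,-s}^2+C_k\big(|w|_{-2}^2+\|F(0)\|_{k,0}^2\big).$$

*Proof.* We first show that, for smooth $f$,

$$\langle F'(w)f,Gf\rangle\le-c|f|_{-s}^2+C|f|_{-1}^2.\tag{15}$$

Put $\psi=Gf$. Lemma 3 gives $|\psi|_{2-s}\asymp|f|_{-s}$ and $|\psi|_1\asymp|f|_{-1}$.

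The field $b$ from Lemma 4 satisfies $b\cdot z=2\rho\,\beta\cdot z$. Also $\langle\psi,b\cdot\nabla\psi\rangle=\frac12\langle T_\beta1,\psi^2\rangle$. So (7), extended by density to $\mathcal H^2$, gives

$$|\langle T_\beta f,\psi\rangle|=|\langle(1+L_{A_0})\psi,b\cdot\nabla\psi\rangle|\le C|\psi|_1^2 .$$

Next, $L_A\psi=f-\psi+L_{A-A_0}\psi$. Lemma 3 gives

$$\langle K_wf,L_A\psi\rangle\ge\langle K_wf,f\rangle-C|f|_{-s}|f|_{-1}-C\|A-A_0\|_{C^1}|f|_{-s}^2 .$$

By (6) and the invariance of $H^{-s}$ under diffeomorphisms,

$$\langle K_wf,f\rangle\asymp\|\Phi_\#(f\mu)\|_{H^{-s}}^2\asymp|f|_{-s}^2 .$$

Since $\|A-A_0\|_{C^1}\le C\varepsilon_0$, (15) follows for small $\varepsilon_0$.

Apply (15) to $f=\mathcal N^kw$. By Lemma 5,

$$(F(w),w)_k\le-c\|w\|_{k,-s}^2+C\|w\|_{k,-1}^2+C_k\big(\|w\|_{k-a/2,-s}+\|F(0)\|_{k,0}\big)\|w\|_{k,-s}.$$

By (4), $\|w\|_{k,-1}\lesssim\|w\|_{k-a/2,-s}$. Splitting into high and low degrees gives, for any $\delta'>0$,

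$$\|w\|_{k-a/2,-s}\le\delta'\|w\|_{k,-s}+C_{k,\delta'}|w|_{-2}.$$

Young's inequality completes the proof. ∎

**Uniformity.** Smallness of $\varepsilon_0$ was used only to define the transformation and to absorb $A-A_0$. Consider references on a fixed ball that are bounded in $C^{m_0+3}$, with $\Psi$ uniformly bi-Lipschitz and $\gamma$ uniformly positive. Over such a family, $\varepsilon_0$ and the constants in $E_k\asymp\|\cdot\|_{k,-1}^2$ can be chosen uniformly.

Now let $w(t)\in\mathcal U$ be a smooth solution of (10). By (4), $E_{k+a/2}\lesssim\|w\|_{k,-s}^2$. Proposition 6 and the same splitting of degrees give

$$\frac d{dt}E_k+cE_{k+a/2}+5E_k\le C_k\big(|w|_{-2}^2+\|F(0)\|_{k,0}^2\big),\tag{16}$$

with $c>0$ independent of $k$. Put $k_j=k_0+ja/2$ and differentiate $\sum_{i\le j}\frac{(ct)^i}{i!}E_{k_i}$. The derivatives of the time weights are cancelled by the dissipation terms. We obtain the smoothing estimate

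$$E_{k_j}(w(t))\le C_jt^{-j}\Big(\sup_{[0,t]}E_{k_0}(w)+\|F(0)\|_{k_j,0}^2\Big),\qquad0<t\le1.\tag{17}$$

## 5. Existence and smoothing

**Proposition 7.** *There are $\varepsilon_1,T>0$ with the following property. If $\|w_0\|_{k_0,-1}\le\varepsilon_1$, then (10) has a solution $w\in C([0,T];C^{5m_0})$ with $w(0)=w_0$ and $\|w(t)\|_{k_0,-1}\le\varepsilon_0/2$. It is smooth on $(0,T]\times\bar B$, and smooth up to $t=0$ if $w_0$ is smooth. The number $\varepsilon_1$ has the same uniformity as $\varepsilon_0$.*

*Proof.* First we show that the diagonals $G_r:\mathcal H^{-1}\to\mathcal H^1$ decay faster than any power of $|r|$. This is a standard argument for operators with off-diagonal decay. Polynomial approximation of $A_0$ gives such decay for $1+L_{A_0}:\mathcal H^1\to\mathcal H^{-1}$. Hence

$$\theta\mapsto e^{i\theta\mathcal N}(1+L_{A_0})e^{-i\theta\mathcal N}$$

is periodic and smooth in operator norm. So is its inverse, whose Fourier coefficients are the $G_r$.

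Let $\chi:[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $J=\chi(\mathcal N/d)$. Since $|\chi(n/d)-\chi(n'/d)|\le C|n-n'|/\max(n,n')$, summing over diagonals gives

$$\|[J,G]f\|_{1,1}\le C|f|_{-1}\quad\text{uniformly in }d.$$

For $v\in\mathcal U$ and $k\ge2$, we also have, by (4), (12) and Lemma 5 with index $k-s$,

$$\|F(v)\|_{k-1,-1}\lesssim\|F(v)\|_{k-s,s-2}\le C_k(1+\|v\|_{k,-s}).$$

Let $w_0$ be smooth. Solve the finite-dimensional equation $\dot w=JF(Jw)$ with $w(0)=Jw_0$. As long as $w\in\mathcal U$, Proposition 6 and the last two estimates give

$$\begin{aligned}\tfrac12\tfrac d{dt}E_k(w)&=(F(Jw),Jw)_k+\langle\mathcal N^kF(Jw),[J,G]\mathcal N^kw\rangle\\&\le-c\|Jw\|_{k,-s}^2+C_k+C_k(1+\|Jw\|_{k,-s})E_k(w)^{1/2}\\&\le C_k(1+E_k(w)).\end{aligned}$$

Take $\varepsilon_1$ to be a small multiple of $\varepsilon_0$, determined by the constants in $E_{k_0}\asymp\|\cdot\|^2_{k_0,-1}$. The case $k=k_0$ gives a time $T\le1$, independent of $d$ and $w_0$, up to which $\|w\|_{k_0,-1}\le\varepsilon_0/2$.

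On $[0,T]$ every $E_k$ is then bounded uniformly in $d$. By (5) and Arzelà–Ascoli, a subsequence converges in every $C([0,T];C^m)$ to a solution of (10). Differentiating the equation gives smoothness in time.

For general $w_0$, use the data $S_jw_0$. The solutions are bounded in $\|\cdot\|_{k_0,-1}$ and their time derivatives are bounded in $C^0$. By (11) they are therefore precompact in $C([0,T];C^{5m_0})$. By (17), any limit is smooth for $t>0$. ∎

### Proof of existence and regularity in Theorem 1

Let $u_0$ be a $C^M$ droplet given by $v$ and an embedding $\Psi$. Extend both slightly. For small $\delta$, the function

$$\gamma=(v\circ\Psi/\rho)^a\,|\det D\Psi|$$

is positive and $C^{M-1}$ near $\bar B_{1+\delta}$. Choose smooth references $(\Psi_n,\gamma_n)\to(\Psi,\gamma)$ in $C^M\times C^{M-1}$. Then

$$v_n:=\big(|\det D\Psi_n|/\gamma_n\big)^{1/a}\,v\circ\Psi_n\longrightarrow\rho\quad\text{in }C^{M-1}(\bar B_{1+\delta}).$$

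For large $n$, the map $y\mapsto z=y/\sqrt{2v_n(y)+|y|^2}$ is a diffeomorphism close to the identity. Put $R_n(z)=\sqrt{2v_n(y)+|y|^2}$. Then $y=R_nz$ and $v_n(y)=\rho(z)R_n^2$.

Thus $u_0=u[w_n]$ with respect to the $n$-th reference, where $w_n\to0$ in $C^{k_0+1}$. By (5) and the uniformity of $\varepsilon_1$, Proposition 7 applies for some fixed large $n$.

The function $\bar u=u[w(t)]$ solves (1). The stated regularity follows from the formulas for $\Phi$, $u[w]$ and $P$. Since $\bar u$ is compactly supported and bounded in $C^a$, its pressure $\bar p$ is bounded in $C^{1+s}$. Also $\nabla\bar p=O(|x|^{2s-N-1})$ at infinity, which is square integrable. So $\bar u$ is a weak solution. ∎

## 6. Uniqueness

Let $\sigma=0$, and let $\bar u=\bar v^a$ on $\Omega_t$ be the solution just constructed. Since $w\in C_tC^{5m_0}$, equation (10) gives $w\in C^1_tC^{2m_0+4}$. Hence $\Phi$, $\bar v\circ\Phi$ and $P$ belong to $C^1([0,T];C^{m_0+1})$. This is the only regularity used in this section.

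Since $\nabla\bar p$ is not Lipschitz across the free boundary, we separate the singular part of the pressure.

**Lemma 8.** *There is $q\in C^1([0,T];C^{m_0}(\mathbb R^N))$, constant outside a fixed ball, such that $r=\bar p-q$ satisfies*

$$r=0\ \text{ on }\bar\Omega_t,\qquad r\ge0,\qquad|\partial_tr-\nabla q\cdot\nabla r|\le Cr .$$

*Proof.* Extend $\bar p|_{\bar\Omega_t}=P\circ\Phi^{-1}$ to a compactly supported $\tilde q\in C^1_tC^{m_0}$. Write $\mathsf d=\operatorname{dist}(x,\Omega_t)$.

*Lower bound.* Let $x_0\in\partial\Omega_t$ have outer normal $\nu$. For small $\delta>0$, the function $\bar p-\tilde q$ vanishes at $x_0$ and at $x_0-\delta\nu$. Taking a second difference gives

$$\frac{(\bar p-\tilde q)(x_0+\delta\nu)}{\delta^{1+s}}=\int\big[\Gamma(y+\nu)+\Gamma(y-\nu)-2\Gamma(y)\big]\frac{\bar u(x_0+\delta y)}{\delta^a}\,dy+O(\delta^{a}).$$

The quotient inside the integral is at most $C|y|^a$. It converges to $|\nabla\bar v(x_0)|^a(-y\cdot\nu)_+^a$ as $\delta\to0$. The bracket is $O(|y|^{2s-N-2})$ at infinity. So dominated convergence applies, uniformly in $(t,x_0)$.

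Integrating first over hyperplanes orthogonal to $\nu$, the limit is a fixed positive multiple of $|\nabla\bar v(x_0)|^a\int_0^\infty\tau^aD(\tau)\,d\tau$. Here

$$D(\tau)=\phi(\tau+1)+\phi(|\tau-1|)-2\phi(\tau),\qquad\phi'(\tau)=-\tau^{2s-2}.$$

The function $D$ is strictly increasing on $(0,1)$. It is positive on $(1,\infty)$, since $\phi$ is strictly convex. Moreover

$$\int_0^\infty D=\lim_{h\to\infty}\Big(\int_h^{h+1}\phi-\int_{h-1}^h\phi\Big)=0 .$$

Thus $D$ changes sign exactly once, from negative to positive, at some $\tau_0$. Consequently $\int\tau^aD=\int(\tau^a-\tau_0^a)D>0$. It follows that $\bar p-\tilde q\ge c\,\mathsf d^{1+s}$ when $\mathsf d\le\delta_0$, for some $\delta_0>0$.

Choose a smooth $\chi(t,x)\ge0$ that vanishes near $\bar\Omega_t$ and equals $1$ where $\mathsf d\ge\delta_0$. Put $q=\tilde q-(1+\|\tilde q\|_\infty)\chi$. Since $\bar p\ge0$, we have $r\ge c\min(\mathsf d,1)^{1+s}$.

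*Upper bound.* Put $b=-\nabla q$. Then $\partial_t\bar u+\operatorname{div}(b\bar u)=0$, so

$$(\partial_t+b\cdot\nabla)\bar p(x)=\int\nabla\Gamma(x-y)\cdot(b(x)-b(y))\,\bar u(y)\,dy .$$

This function is continuous and bounded. It is also bounded in $C^{1+s}$ on any fixed ball. To see this, write

$$b(x)-b(y)=\Big(\int_0^1Db(y+\theta(x-y))\,d\theta\Big)(x-y)$$

and expand the matrix in a Fourier series in $(x,y)$, as in Lemma 3. We are reduced to convolutions with $x_j\partial_i\Gamma$. These kernels are smooth off the origin and homogeneous of degree $2s-N$. By the classical Schauder estimate they map compactly supported $C^a$ functions to $C^{a+2s}_{\rm loc}=C^{1+s}_{\rm loc}$.

Thus $(\partial_t+b\cdot\nabla)r$ is bounded, is locally bounded in $C^{1+s}$, and vanishes in $\Omega_t$. Its absolute value is therefore at most $C\min(\mathsf d,1)^{1+s}\le Cr$. ∎

### Proof of uniqueness in Theorem 1

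Let $u$ be any weak solution with datum $u_0$ and pressure $p$. Put $f=u-\bar u$ and

$$\mathcal E(t)=\frac12\int f\,\Gamma*f+\int ru .$$

Both terms are nonnegative and vanish initially. The first is the modulated energy of [10].

Since $\bar u\nabla\bar p=\bar u\nabla q$,

$$\partial_tf=\operatorname{div}\big(u\nabla(p-q)+f\nabla q\big).$$

This flux and $\nabla\Gamma*f=\nabla(p-q-r)$ both lie in $L^2_{t,x}$. A Fourier cutoff therefore justifies testing with $\Gamma*f$.

The function $r$ is bounded and $C^1$ with bounded derivatives, and $u\nabla p\in L^1_{t,x}$. So we may also test the equation for $u$ with $r$. In the time-integrated sense,

$$\begin{aligned}\mathcal E'&=-\int u\nabla(p-q)\cdot\nabla(p-q-r)-\int f\nabla q\cdot\nabla\Gamma*f+\int u(\partial_tr-\nabla p\cdot\nabla r)\\&=-\int u|\nabla(p-q)|^2+\int f\,b\cdot\nabla\Gamma*f+\int u(\partial_tr-\nabla q\cdot\nabla r).\end{aligned}$$

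By Lemma 8, the last term is at most $C\int ru$.

By Plancherel and symmetrization, the middle term is bounded by

$$C\iint|\hat b(\xi-\xi')|\,\Big|\frac{\xi}{|\xi|^{2s}}-\frac{\xi'}{|\xi'|^{2s}}\Big|\,|\hat f(\xi)||\hat f(\xi')|\,d\xi\,d\xi' .$$

The difference of the two symbols is at most $C|\xi-\xi'||\xi|^{-s}|\xi'|^{-s}$. For comparable frequencies this follows from Lipschitz continuity on annuli, and otherwise from the triangle inequality. Young's inequality now bounds the middle term by $C\|\widehat{\nabla b}\|_{L^1}\|f\|_{\dot H^{-s}}^2$.

Hence $\mathcal E(t)\le C\int_0^t\mathcal E$. Gronwall's lemma gives $\mathcal E=0$, so $u=\bar u$. ∎

## 7. Proof of Theorem 2

Take $\sigma=1$, $\Psi=\mathrm{id}$ and $\gamma=1$. At $w=0$ the function $P$ is constant. Thus $F(0)=0$, and Lemma 4 gives $F'(0)=-LK$. Write $E=E_{k_0}(w)$. By (11) and (12), equation (10) becomes

$$\partial_tw=-LKw+Q(w),\qquad|Q(w)|_{-2}\le CE .\tag{18}$$

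The inversion in Section 5 gives $u_0=u[w_0]$ with $\|w_0\|_{k_0,-1}\le C\varepsilon$. By (8), the mass condition says $\int w_0\,d\mu=0$. This is preserved by (10).

**Global existence and decay.** First let $w_0$ be smooth, and put $y=|w|_{-2}$. From (3), (18) and (16),

$$y(t)\le e^{-t}y(0)+C\int_0^te^{-(t-t')}E\,dt',\qquad E(t)\le e^{-5t}E(0)+C\int_0^te^{-5(t-t')}y^2\,dt'.\tag{19}$$

Let $H(t)=\sup_{t'\le t}e^{2t'}E(t')$. Then $y(t)\le C(\varepsilon+H(t))e^{-t}$, and hence $H\le C(\varepsilon+H)^2$. For small $\varepsilon$, continuity gives $H\le C\varepsilon^2$.

Proposition 7 can therefore be restarted indefinitely, and

$$E(t)\le C\varepsilon^2e^{-2t}.$$

For general $w_0$, use the mean-zero data $S_jw_0$ and pass to the limit as in Proposition 7. Estimate (17) on $[t-\frac12,t]$, together with (5), gives $\|w(t)\|_{C^j}\le C_j\varepsilon e^{-t}$ for $t\ge1$. The same bound holds for $R-1$. Section 6 applies after undoing the self-similar scaling, so the weak solution is unique for all time.

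**Centred data.** Since $\Gamma$ is even, $\int u\nabla\Gamma*u=0$. Hence $\frac d{dt}\int xu=-\int xu$. If $\int xu_0=0$, then (8) gives

$$0=\int xu=\langle w,z\rangle+O(\|w\|^2),$$

so $\|\Pi_1w\|\le C\varepsilon^2e^{-2t}$.

On $\mathcal P_1^\perp$, apply Duhamel's formula to (18), using (3) and $\lambda_*<2$. We obtain $y\le C\varepsilon e^{-\lambda_*t}$. The second inequality in (19), followed by (17) and (5), gives this rate in every $C^j$.

**Sharpness.** The translates $U(x-e^{-t}x_0)$ are exact solutions and attain the first rate.

For the second rate, take $w_0=\varepsilon z_1z_2\in\mathcal V_{0,2}$. The datum $u[w_0]$ is even, has the mass of $U$, and satisfies the hypotheses for small $\varepsilon$. By (18),

$$\lim_{t\to\infty}e^{\lambda_*t}\langle w(t),z_1z_2\rangle=\varepsilon\|z_1z_2\|^2+O(\varepsilon^2)\ne0 .\qquad∎$$
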